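\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[round]{natbib}
\usepackage[margin=1.3in]{geometry}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}
\newtheorem{theo}[prop]{Theorem}
\newtheorem{coro}[prop]{Corollary}

\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\htau}{\hat{\tau}}

\title{Treatment Effect Estimation in Logistic Regression\\
with Nearly as Many Covariates as Observations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Adjusting for many covariates or fixed effects biases the maximum likelihood
estimate of a treatment effect in logistic regression. We determine, up to a
logarithmic factor, how many such nuisance parameters can be tolerated when the
design is arbitrary and the treatment is not modeled. With $n$ observations and
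$k$ covariates, the $1/\sqrt n$ rate is attainable for every design when
$k\le cn/\log n$. For some designs this rate requires $k=O(n/\log\log n)$, and
consistency requires $k=o(n)$. For fixed effect designs, $k\le cn$ is enough. In
particular, the two-way fixed effect logit model has a polynomial-time
$\sqrt n$-consistent estimator on every network whose average degree exceeds a
constant. We also give efficient confidence intervals with finite-sample coverage
guarantees. The results rest on an orthogonal transformation of the product of
treatment and outcome.
\end{abstract}

\section{Introduction}

Logistic regression is the usual tool for measuring the effect of a treatment on
a binary outcome, and it is often run with a very large number of controls
\citep[e.g.,][]{chamberlain80,fvw16,sur19}. These may be measured confounders, or
they may be indicators for units, periods or markets. It has been known since
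\citet{neyman48} that the errors made in fitting so many parameters can
contaminate the one coefficient of interest.

As an example, suppose we record $n$ encounters between patients and physicians,
along with the treatment given and whether the patient recovered. We would like
to allow a fixed effect for every patient and every physician. If each of them
appears in a bounded number of encounters, then the number of effects is
proportional to $n$ and none can be estimated consistently. It may also never
happen that two patients see the same two physicians, in which case there is no
difference-in-differences comparison of four encounters that removes the effects.

We ask how many controls can be included while still estimating the treatment
effect at the parametric rate. Two features make the question difficult. The model
is nonlinear, so the controls cannot be projected out as in least squares. And we
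place no conditions on the design, which may be sparse, ill-conditioned, or
contain points of high leverage.

Formally, let $Z\in\RR^{n\times k}$ be a fixed matrix of covariates; if the
covariates are random, we condition on them. We observe independent pairs
$(W_i,Y_i)$, with treatment $W_i\in[0,1]$ and outcome $Y_i\in\{0,1\}$, such that
\begin{equation}\label{eq:model}
\PP[Y_i=1\mid W_i]=\Lambda(\tau W_i+\eta_i),\qquad \eta=Z\beta,\qquad
\Lambda(u)=\frac{1}{1+e^{-u}} .
\end{equation}
Our target is the log odds ratio $\tau$. The distribution of $W_i$ is unknown and
may vary with $i$ in any way. We only assume overlap and boundedness: for fixed
constants $0<\kappa\le1/5$ and $B\ge1$,
\begin{equation}\label{eq:overlap}
\Var[W_i]\ge\kappa,\qquad |\tau|\le B,\qquad |\eta_i|\le B\qquad\text{for all }i.
\end{equation}
We write $\mathcal P(Z)$ for the set of distributions satisfying
\eqref{eq:model} and \eqref{eq:overlap}. The letters $c$ and $K$ denote positive
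constants that depend only on $\kappa$ and $B$ and may change from line to line.

The textbook approach is to fit $\tau$ and $\beta$ jointly by maximum likelihood.
This is asymptotically unbiased when $k$ is small relative to $\sqrt n$
\citep{portnoy88,he00}, but it can fail badly beyond that point. With matched
pairs, for instance, the estimate converges to $2\tau$ \citep{abrevaya97}.

Another natural approach is to condition on $Z^\top Y$, which is sufficient for
$\beta$ \citep{cox58}. This removes the nuisance exactly, but it may also remove
all the information. With even one continuous covariate, $Z^\top Y$ typically
determines $Y$, and the conditional distribution is a point mass. With crossed
fixed effects, the conditional distribution lives on a complicated set of tables,
and it is unclear how much it says about $\tau$.

We show that conditioning costs little as long as the conditioning statistic can
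be written down using a small number of bits per observation. Our starting point
is the orthogonal transformation of \citet{nie19}, which isolates the interaction
of two factors by making it conditionally mean zero given either one. We apply it
with the treatment and the outcome as the two factors, and prove that the
resulting score is almost unpredictable from the treatments together with any
short summary of the outcomes. This leads to the bounds
\begin{equation}\label{eq:main}
c\left(\frac1n+\exp\big(-e^{Kn/k}\big)\right)\ \le\
\sup_{Z\in\RR^{n\times k}}\ \inf_{\htau}\ \sup_{\mathcal P(Z)}\E\big[(\htau-\tau)^2\big]
\ \le\ K\left(\frac1n+e^{-cn/k}\right)
\end{equation}
for all $1\le k\le n$. Thus $\tau$ can be estimated consistently for all designs
if and only if $k=o(n)$, and at the $1/\sqrt n$ rate whenever $k\le cn/\log n$.
For designs made of a fixed number of sets of fixed effects, we obtain the
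$1/\sqrt n$ rate with $k$ proportional to $n$, however the sets are crossed.

Two questions are left open. For general designs, \eqref{eq:main} places the
threshold for the parametric rate between $n/\log n$ and $n/\log\log n$, and we do
not close this gap. Also, we give a polynomial-time implementation for two-way
fixed effects, but know only an exponential-time one for general $Z$.

\section{Related Work}

Asymptotic normality of the maximum likelihood estimator with growing dimension
was established by \citet{portnoy88} and \citet{he00}, under conditions of the
form $k^2/n\to0$ up to logarithms. Bias corrections extend this range.
\citet{lin24} reach $k=o(n^{2/3})$ with the jackknife, \citet{sartori03} reaches
$k=o(n^{3/4})$ in stratified models with the modified profile likelihood, and
corrections of higher order come close to linear dimension in regular models
\citep[e.g.,][]{koltchinskii22}. These arguments expand around an estimate of the
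nuisance, and need conditions that make it accurate. \citet{sur19} and
\citet{zhao22} allow $k$ proportional to $n$ for Gaussian covariates.
Theorem~\ref{theo:lower} shows that this is impossible for general designs. Linear
outcome models are much better understood, both with many covariates
\citep{cattaneo18} and with black-box learners \citep{gu26,hu26}. Doubly robust
methods for the odds ratio \citep{tchetgen10,tan19} bring in a second model for
the treatment, which we do not have.

With a single set of fixed effects, the conditional likelihood factors over groups
and is $\sqrt n$-consistent \citep{andersen70,chamberlain80}. With two sets,
\citet{fvw16} correct the bias in dense panels where both dimensions grow, and
\citet{bonhomme24b} reduce it further using higher-order orthogonality.
\citet{charbonneau17}, \citet{graham17} and \citet{jochmans18} eliminate the
effects using outcomes among quadruples of nodes, and \citet{bonhomme24a} derive
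restrictions for other subnetworks. Such methods need either many observations per
effect or many short cycles in the graph of observations. \citet{jochmans19} study
sparse graphs in the linear model. We are not aware of an earlier
$\sqrt n$-consistent estimator for the logit model on general graphs of bounded
degree. Unlike some of these papers, we do require treatments to be independent
across observations given the design.

The estimator we analyze is classical in form. Exact conditional inference goes
back to \citet{cox58}; see also \citet{mehta95}. Conditioning only approximately,
so as to avoid degeneracy, was proposed by \citet{pierce99} and developed by
\citet{barber22}. Our contribution is to bound the information that survives
conditioning, for every design and in nearly linear dimension.

Our analysis combines two ideas. The first is the decomposition of \citet{nie19},
which extends that of \citet{robinson88}. The second comes from communication
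complexity: two parties holding long vectors cannot estimate their inner product
to within $\sqrt n$ without exchanging a number of bits of order $n$
\citep{indyk03,chakrabarti12}. The closest result is by \citet{hadar19}, who bound
the information about a correlation carried by a short transcript.
Proposition~\ref{prop:summary} is a one-way, $\chi^2$ analogue of their bound, and
its proof uses a mixture device similar to their correlation shift. Those papers
prove impossibility results. Here the bound yields an estimator, because
information that is missing from the conditioning statistic must remain in the
conditional distribution.

\section{An Orthogonal Transformation for the Logistic Model}

\citet{nie19} estimate the interaction of a state indicator and a time indicator
by subtracting an additive function from their product, chosen so that what
remains has mean zero given either indicator. In \eqref{eq:model}, $\tau$ is also
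an interaction: the joint density of $(W_i,Y_i)$ equals $\exp(\tau wy+\eta_iy)$
times a function of $w$. To apply the same construction, write
\begin{equation}\label{eq:notation}
p_i=\Lambda(\tau W_i+\eta_i),\qquad v_i=p_i(1-p_i),\qquad
\mu_i=\frac{\E[v_iW_i]}{\E[v_i]},\qquad r=\Lambda(-2B-1).
\end{equation}
All proofs are collected in the Supplemental Materials.

\begin{prop}\label{prop:decomp}
Under \eqref{eq:model} and \eqref{eq:overlap}, the variables
$C_i=(W_i-\mu_i)(Y_i-p_i)$ satisfy
\begin{equation}\label{eq:decomp}
W_iY_i=C_i+\mu_iY_i+(W_i-\mu_i)p_i,\qquad \E[C_i\mid W_i]=\E[C_i\mid Y_i]=0 .
\end{equation}
Furthermore, $I_n=\sum_i\E[C_i^2]$ lies between $\kappa rn/2$ and $n$.
\end{prop}

When $W_i$ is binary, $C_i$ is exactly the regressor of \citet{nie19}, with
treatment and outcome in place of state and time. It is also the efficient score
for $\tau$ in the partially linear logistic model \citep{tchetgen10,tan19}. We
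cannot compute it, since $\mu_i$ and $p_i$ may be impossible to estimate. However,
orthogonality to both factors has a second consequence, which lets us use $C_i$ in
the analysis alone.

\begin{prop}\label{prop:summary}
Suppose that the pairs $(W_i,Y_i)$ are independent, with
$r\le\PP[Y_i=1\mid W_i]\le1-r$. Let $H_i=H_i(W_i,Y_i)$ satisfy
\[
\E[H_i\mid W_i]=\E[H_i\mid Y_i]=0,\qquad |H_i|\le r\rho,
\]
for some $\rho\le1$. Then, for every function $D$ of $Y=(Y_1,\dots,Y_n)$ that
takes at most $N$ values,
\begin{equation}\label{eq:summary}
\E\left[\E\Big[\prod_{i=1}^n(1+H_i)\ \Big|\ W,D\Big]^2\right]\le N^{2\rho^2}.
\end{equation}
\end{prop}

To interpret this, take $H_i=gC_i$ and let $g\to0$. We find that
\[
\Var\Big[\E\Big[\sum_iC_i\ \Big|\ W,D\Big]\Big]\le 2r^{-2}\log N,
\]
whereas $\sum_iC_i$ itself has variance of order $n$. Conditioning on all the
treatments and on a summary of the outcomes therefore uses up only a constant
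amount of this variance per bit of the summary. Nothing about the summary matters
other than its length, and this is why the design can be arbitrary.

\section{The Conditional Likelihood Estimator}

We now choose a summary $D$ that is short and also nearly determines $\eta^\top Y$.
We measure the second property by
\begin{equation}\label{eq:omega}
\omega=\max\big\{|\eta^\top(y-y')|:\ y,y'\in\{0,1\}^n,\ D(y)=D(y')\big\}.
\end{equation}
We call $Z$ a \emph{$q$-way design} if its entries are integers and
$\sum_j|Z_{ij}|\le q$ for each $i$. This covers any $q$ sets of fixed effects, as
well as paired comparisons. Write $P_Z$ for the orthogonal projection onto the
column space of $Z$. The \textbf{conditional likelihood (CL)} estimator is given in
Algorithm~1.

\begin{center}
\fbox{\begin{minipage}{0.93\textwidth}
\textbf{Algorithm 1: Conditional Likelihood Estimator (CL)}
\begin{enumerate}
\item Choose a function $D$ on $\{0,1\}^n$ using only $Z$. For a $q$-way design,
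take $D(y)=Z^\top y$. For a general design, fix $\varepsilon\in(0,1]$, choose a
maximal $\varepsilon\sqrt n$-separated subset of $\{P_Zy:y\in\{0,1\}^n\}$, and let
$D(y)$ be its closest point to $P_Zy$, breaking ties by a fixed rule.
\item Let $A=\{y:D(y)=D(Y)\}$, and define
\[
\ell(t)=-\log\sum_{y\in A}\exp\big(t\,W^\top(y-Y)\big).
\]
\item Return any $\htau\in[-B,B]$ such that
$\ell(\htau)\ge\max_{|t|\le B}\ell(t)-3$.
\end{enumerate}
\end{minipage}}
\end{center}

Let $S=W^\top Y$. When $\omega=0$, the score is $\ell'(\tau)=S-\E[S\mid W,D]$. It
is the product of treatment and outcome, orthogonalized against every function of
the treatments and the summary. The slack in step 3 allows for approximate
computation.

\begin{theo}\label{theo:rate}
There are constants $c_0,\delta_0>0$, depending only on $\kappa$ and $B$, such that
the following holds under \eqref{eq:model} and \eqref{eq:overlap}. Let $D$ be any
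function of $Y$ taking at most $N\le e^{c_0n}$ values, and let $\htau$ be obtained
from steps 2 and 3 of Algorithm~1. Then
\begin{equation}\label{eq:tail}
\PP\big[|\htau-\tau|\ge\delta\big]\le K\exp\big(\omega/2-cn\delta^2\big)
\quad\text{for }0<\delta\le\delta_0,
\end{equation}
and $\E[(\htau-\tau)^2]\le K(1+\omega)/n$.
\end{theo}

It remains to count the values of the two summaries in step 1.

\begin{coro}\label{coro:designs}
For a general design, step 1 gives $N\le(3/\varepsilon)^k$ and
$\omega\le2B\varepsilon n$. With $\varepsilon=\min\{1,3e^{-c_0n/k}\}$,
\[
\sup_{\mathcal P(Z)}\E\big[(\htau-\tau)^2\big]\le K\Big(\frac1n+e^{-c_0n/k}\Big).
\]
For a $q$-way design, step 1 gives $N\le\{2e(1+qn/k)\}^k$ and $\omega=0$. Hence
there is $c_q>0$, depending only on $q$, $\kappa$ and $B$, such that
$\sup_{\mathcal P(Z)}\E[(\htau-\tau)^2]\le K/n$ whenever $k\le c_qn$.
\end{coro}

The covariates are often basis functions, so that $\eta=Z\beta$ holds only
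approximately. The next result shows that the bias of CL is then at most
proportional to the root mean squared approximation error.

\begin{prop}\label{prop:misspec}
In the setting of Theorem~\ref{theo:rate}, suppose that the data are generated with
$\eta$ replaced by an arbitrary $\eta'\in[-B,B]^n$, while $\omega$ is still defined
using $\eta$. Then
\[
\E\big[(\htau-\tau)^2\big]\le K\big(1+\omega+\|\eta-\eta'\|_2^2\big)/n .
\]
\end{prop}

For example, suppose that $\eta'_i=f(X_i)$ for an $s$-H\"older function $f$ on
$[0,1]^d$. Piecewise polynomials with $k\asymp n/\log n$ terms give a mean squared
error of order $1/n+(n/\log n)^{-2s/d}$. The parametric rate thus holds for
$s>d/2$, with no smoothness in the treatment assignment and no condition on the
distribution of the $X_i$.

\section{Efficient Confidence Intervals with Many Covariates}

Inference does not require a limit theorem for $\htau$. Let $\PP_t^*$ be the
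distribution on $A$ with mass proportional to $\exp(tW^\top y)$, which we call the
working distribution. With $U$ an independent uniform variable used to break ties,
define
\begin{equation}\label{eq:pvalue}
\pi(t)=\PP^*_t[W^\top y>S]+U\,\PP^*_t[W^\top y=S].
\end{equation}
This $p$-value is nondecreasing in $t$. For $\alpha\in(0,1]$, we set
\[
\tau_-=\inf\{t:\pi(t)>\alpha/2\},\qquad \tau_+=\sup\{t:\pi(t)<1-\alpha/2\}.
\]

\begin{theo}\label{theo:ci}
Under \eqref{eq:model}, $\PP[\tau_-\le\tau\le\tau_+]\ge1-\alpha e^{\omega}$ for
every $n$. Consider furthermore a sequence of problems satisfying
\eqref{eq:overlap}, with $\log N=o(n)$ and $\omega\to0$, and let
$z=\Phi^{-1}(1-\alpha/2)$. Then, for every $h>0$,
\begin{equation}\label{eq:efficient}
\begin{split}
\limsup_{n\to\infty}\PP\big[\sqrt{I_n}\,(\tau-\tau_-)>h\big]&\le\Phi(z-h),\\
\limsup_{n\to\infty}\PP\big[\sqrt{I_n}\,(\tau_+-\tau)>h\big]&\le\Phi(z-h).
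\end{split}
\end{equation}
\end{theo}

By Corollary~\ref{coro:designs}, the conditions hold for every design with
$k=o(n/\log n)$, taking $\varepsilon=n^{-2}$. They hold for every $q$-way design
with $k=o(n)$, where the coverage is at least $1-\alpha$ in finite samples.

The right-hand side of \eqref{eq:efficient} is the limit achieved by a Wald
interval around an estimator with distribution $\mathcal N(\tau,1/I_n)$. This is the
semiparametric efficiency bound. It cannot be improved in general, because $I_n$
is also the efficient information in the parametric model \eqref{eq:model}
whenever $(\mu_1,\dots,\mu_n)$ lies in the column space of $Z$. We reach it without
estimating $\beta$ or any feature of the treatment distribution.

\section{A Limit on the Number of Covariates}

In a linear model, least squares remains $\sqrt n$-consistent when $k$ is a
constant fraction of $n$. Corollary~\ref{coro:designs} shows that the same is true
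of logistic regression with fixed effects, if the fraction is small. For general
covariates it is false.

\begin{theo}\label{theo:lower}
For all $1\le k\le n$, there is a design $Z\in\RR^{n\times k}$ such that
\[
\inf_{\htau}\sup_{\mathcal P(Z)}\E\big[(\htau-\tau)^2\big]\ge
c\left(\frac1n+\exp\big(-e^{Kn/k}\big)\right).
\]
The bound already holds for binary treatments. When $k=n$, the design is the
identity matrix.
\end{theo}

The design splits the sample into $k$ groups and gives each group its own slope on
one regressor. The proof finds two values of $\tau$ whose mixtures over the
nuisance parameters coincide, using a convexity argument in the spirit of
\citet{chamberlain10}. Together with Corollary~\ref{coro:designs}, this proves
\eqref{eq:main}.

\section{Application}

We return to the two-way model. Observations are the $n$ edges of a bipartite
multigraph with $k$ vertices. If edge $i$ joins the vertices $a(i)$ and $b(i)$, then
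\begin{equation}\label{eq:twoway}
\PP[Y_i=1\mid W_i]=\Lambda\big(\tau W_i+\beta_{a(i)}+\beta_{b(i)}\big).
\end{equation}
The statistic $Z^\top Y$ lists the number of successes at each vertex. Two outcome
vectors have the same list exactly when their difference is a sum of cycles with
alternating signs. A cycle of length four is an ordinary difference-in-differences
contrast, and CL uses such contrasts of all lengths at once.

\begin{prop}\label{prop:compute}
Under \eqref{eq:overlap} and \eqref{eq:twoway}, there is a randomized algorithm,
running in time polynomial in $n$, whose output satisfies
$\E[(\htau-\tau)^2]\le K/n$ on every bipartite multigraph with average degree
$2n/k\ge2/c_2$.
\end{prop}

No connectivity, expansion or regularity is needed. In particular, the result
covers regular graphs of fixed degree whose shortest cycle has length of order
$\log n$ \citep{erdos63}. In such a graph every bounded set of edges is a forest,
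and on a forest the vertex totals determine the outcomes. Conditional likelihoods
built from small subnetworks therefore have no data to work with, while CL
converges at the parametric rate.

Some lower bound on the average degree is necessary. If the whole graph is a
forest, then the columns of $Z$ span $\RR^n$, and Theorem~\ref{theo:lower} with
$k=n$ rules out consistency. At the other end, Theorem~\ref{theo:ci} gives
efficiency as soon as the average degree tends to infinity, however slowly.

\pagebreak
\begin{center}\textbf{\LARGE Supplemental Materials}\end{center}
\setcounter{section}{0}
\setcounter{equation}{0}
\renewcommand{\thesection}{S\arabic{section}}
\renewcommand{\theequation}{S\arabic{equation}}

\section{Proof of Proposition \ref{prop:decomp}}

The identity follows by expanding $C_i$, and $\E[C_i\mid W_i]=0$ because
$\E[Y_i\mid W_i]=p_i$. By the definition of $\mu_i$,
\[
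\E[C_iY_i]=\E[(W_i-\mu_i)v_i]=0 .
\]
Since $Y_i$ is binary and $\E[C_i]=0$, this gives $\E[C_i\mid Y_i]=0$. Finally,
$\E[C_i^2]=\E[v_i(W_i-\mu_i)^2]$, where $v_i\ge r/2$ and
$\E[(W_i-\mu_i)^2]\ge\kappa$. The upper bound holds because $\mu_i\in[0,1]$, so that
$|C_i|\le1$. \qed

\section{Proof of Proposition \ref{prop:summary}}

We use the hypercontractive inequality of \citet{bonami70}; see
\citet[Chapter 9]{odonnell14}. For a finite set $F$ and $f:\{0,1\}^F\to\RR$, write
$\hat f(J)=\E[f(y)\prod_{i\in J}(2y_i-1)]$, with $y$ uniform. Then, for
$0\le\rho\le1$,
\begin{equation}\label{eq:bonami}
\sum_{J\subseteq F}\rho^{2|J|}\hat f(J)^2\le
\E\big[|f(y)|^{1+\rho^2}\big]^{2/(1+\rho^2)} .
\end{equation}

Let $P$ be the distribution of the data, with $p_i=P[Y_i=1\mid W_i]$, and let $Q$
have density $\prod_i(1+H_i)$ with respect to $P$. Under $Q$ the pairs are
independent. As $\E[H_i\mid W_i]=0$, each $W_i$ keeps its distribution, and
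\[
Q[Y_i=1\mid W_i]=p_i+r\phi_i,\qquad \phi_i=r^{-1}\E[H_iY_i\mid W_i].
\]
We have $|\phi_i|\le\rho$. The other orthogonality condition,
$\E[H_i\mid Y_i]=0$, gives $\E[\phi_i]=0$.

We now generate both distributions using a common latent set $F$, which contains
each index independently with probability $2r$, independently of $W$. Given $F$ and
$W$, draw the outcomes independently as follows. For $i\notin F$, the success
probability is $(p_i-r)/(1-2r)$ under both $P$ and $Q$. For $i\in F$, it is $1/2$
under $P$ and $(1+\phi_i)/2$ under $Q$. Averaging over $F$ recovers $P$ and $Q$. The
likelihood ratio on the enlarged space is
\[
\tilde R=\prod_{i\in F}\big(1+\phi_i(2Y_i-1)\big),
\qquad\text{and so}\qquad
\E[\tilde R\mid W,Y]=\prod_{i=1}^n(1+H_i).
\]
Let $\mathcal G$ be generated by $F$ and the pairs $(W_i,Y_i)$ with $i\notin F$. By
Jensen's inequality, it is enough to bound the second moment of
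$\E[\tilde R\mid\mathcal G,W,D]$ under $P$.

Condition on $\mathcal G$. Under $P$, the vector $Y_F$ is then uniform and
independent of $W_F$, and the $\phi_i$ with $i\in F$ are independent with mean zero.
The function $D$ partitions $\{0,1\}^F$ into at most $N$ nonempty sets. Write
$\vol(A)$ for the uniform measure of such a set. On the event $Y_F\in A$, expanding
the product gives
\[
\E[\tilde R\mid\mathcal G,W,D]=\frac1{\vol(A)}\sum_{J\subseteq F}
\widehat{\mathbf 1_A}(J)\prod_{i\in J}\phi_i .
\]
The products $\prod_{i\in J}\phi_i$ are orthogonal for distinct $J$, and their second
moments are at most $\rho^{2|J|}$. The conditional second moment is thus at most
\[
\sum_A\frac1{\vol(A)}\sum_{J\subseteq F}\rho^{2|J|}\,\widehat{\mathbf 1_A}(J)^2
\le\sum_A\vol(A)^{\frac{1-\rho^2}{1+\rho^2}}
\le N^{\frac{2\rho^2}{1+\rho^2}}\le N^{2\rho^2}.
\]
The first inequality is \eqref{eq:bonami}. The second follows from concavity and
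$\sum_A\vol(A)=1$. \qed

\section{Proof of Theorem \ref{theo:rate}}

Set $\delta_0=4r^2<1$, $c_1=\kappa r^2/16$ and $c_0=2r^4c_1$. We may assume that
$\log(n+1)\le c_0n$, since the finitely many other values of $n$ are covered by
enlarging $K$. Fix $\delta$ of either sign with $0<|\delta|\le\delta_0$.
Expectations without a subscript are under the true distribution $P$.

Given $(W,D)$, the distribution of $Y$ on $A$ is proportional to
$\exp(\tau W^\top y+\eta^\top y)$. Recall that $\PP^*_\tau$ omits the second term. By
\eqref{eq:omega},
\begin{equation}\label{eq:working}
e^{-\omega}\le\frac{\PP^*_\tau[y]}{P[Y=y\mid W,D]}\le e^{\omega}
\qquad\text{for all }y\in A .
\end{equation}

\paragraph{An alternative with the same margins.}
By monotonicity and continuity, there is a number $b_i$ between $-\delta$ and $0$
such that
\[
q_i=\Lambda\big((\tau+\delta)W_i+\eta_i+b_i\big)\qquad\text{satisfies}\qquad
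\E[q_i]=\E[p_i].
\]
Let $Q$ be the distribution with the same treatments and with success probabilities
$q_i$. We do not need $Q$ to belong to $\mathcal P(Z)$. Its likelihood ratio has the
form
\begin{equation}\label{eq:ratio}
R=\frac{dQ}{dP}=\exp\big(\delta S+b^\top Y+\gamma(W)\big)
\end{equation}
for some function $\gamma$. Since $|\delta W_i+b_i|\le|\delta|\le1$, both $p_i$ and
$q_i$ lie in $[r,1-r]$, and
\[
\frac r2\,|\delta W_i+b_i|\le|q_i-p_i|\le\frac{|\delta|}4 .
\]
For $p,q\in[0,1]$ we have $\sqrt{pq}+\sqrt{(1-p)(1-q)}\le1-(p-q)^2/4$. Together with
$\E[(\delta W_i+b_i)^2]\ge\kappa\delta^2$, this yields
\begin{equation}\label{eq:affinity}
\E\big[\sqrt R\,\big]\le\exp(-c_1n\delta^2).
\end{equation}

\paragraph{The summary does not distinguish $P$ from $Q$.}
Define $D'=(D,\lfloor b^\top Y\rfloor)$. This is a function of $Y$ with at most
$(n+1)N\le e^{2c_0n}$ values. Let $L=\E[R\mid W,D']$.

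We apply Proposition~\ref{prop:summary} under $Q$, with $H_i=dP_i/dQ_i-1$, where
$P_i$ and $Q_i$ are the distributions of the $i$-th pair. Both conditional means of
$H_i$ vanish under $Q$, because $P_i$ and $Q_i$ have the same two marginals. Also
$|H_i|\le|\delta|/(4r)$, so we can take $\rho=|\delta|/(4r^2)\le1$. Since
$\E_Q[1/R\mid W,D']=1/L$, we obtain
\begin{equation}\label{eq:inverse}
\E[1/L]=\E_Q[1/L^2]\le\exp\big(4\rho^2c_0n\big)=\exp(c_1n\delta^2/2).
\end{equation}

\paragraph{The conditional distribution does.}
Consider the conditional affinities
\[
a=\frac{\E[e^{\delta S/2}\mid W,D]}{\E[e^{\delta S}\mid W,D]^{1/2}},\qquad
a'=\frac{\E[e^{\delta S/2}\mid W,D']}{\E[e^{\delta S}\mid W,D']^{1/2}},
\]
which both lie in $[0,1]$. By \eqref{eq:ratio}, $R$ equals $e^{\delta S}$ times a
function of $(W,D')$ times a factor in $[1,e)$. Therefore
$a'\le e^{1/2}L^{-1/2}\E[\sqrt R\mid W,D']$. We split according to whether $1/L$
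exceeds $\exp(c_1n\delta^2)$. On that event we use $a'\le1$, Markov's inequality and
\eqref{eq:inverse}, and off it we use \eqref{eq:affinity}. This gives
\[
\E[a']\le(1+e^{1/2})\exp(-c_1n\delta^2/2).
\]
To pass from $D'$ to $D$, apply the Cauchy--Schwarz inequality:
\begin{align*}
\E[e^{\delta S/2}\mid W,D]
&=\E\Big[a'\,\E[e^{\delta S}\mid W,D']^{1/2}\ \Big|\ W,D\Big]\\
&\le\E[a'^2\mid W,D]^{1/2}\ \E[e^{\delta S}\mid W,D]^{1/2}.
\end{align*}
Thus $a\le\E[a'\mid W,D]^{1/2}$, and so
\begin{equation}\label{eq:abound}
\E[a]\le\E[a']^{1/2}\le2\exp(-c_1n\delta^2/4).
\end{equation}

\paragraph{Conclusion.}
Suppose that $\tau+\delta$ lies between $\tau$ and $\htau$. As $\ell$ is concave and
$\ell(\htau)\ge\ell(\tau)-3$, we have $\ell(\tau+\delta)\ge\ell(\tau)-3$. Now
\[
\ell(\tau+\delta)-\ell(\tau)=\delta S-\log\sum_{y\in A}\PP^*_\tau[y]\,e^{\delta W^\top y},
\]
and so \eqref{eq:working} implies that
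$e^{\delta S}\ge e^{-3-\omega}\,\E[e^{\delta S}\mid W,D]$. Taking square roots and
using Markov's inequality, this event has probability at most
$e^{(3+\omega)/2}\,\E[a]$. Applying \eqref{eq:abound} with both signs of $\delta$
proves \eqref{eq:tail}.

For the second claim, note that $|\htau-\tau|\le2B$. Hence
\[
\E\big[(\htau-\tau)^2\big]\le\int_0^{\delta_0^2}\min\big\{1,Ke^{\omega/2-cnu}\big\}\,du
+4B^2\min\big\{1,Ke^{\omega/2-cn\delta_0^2}\big\}.
\]
The integral is at most a constant times $(1+\omega)/n$. The last term is
exponentially small in $n$ if $\omega\le cn\delta_0^2$, and is at most a constant
times $\omega/n$ otherwise. \qed

\section{Proof of Corollary \ref{coro:designs}}

The points $P_Zy$ lie in a ball of radius $\sqrt n$ in a space of dimension at most
$k$. Comparing volumes gives $N\le(1+2/\varepsilon)^k\le(3/\varepsilon)^k$. By
maximality, $P_Zy$ is within $\varepsilon\sqrt n$ of $D(y)$. If $D(y)=D(y')$, then
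\[
|\eta^\top(y-y')|=|\eta^\top P_Z(y-y')|\le B\sqrt n\cdot2\varepsilon\sqrt n .
\]
If $3e^{-c_0n/k}\le1$, our choice of $\varepsilon$ gives $N\le e^{c_0n}$ and
$\omega/n\le6Be^{-c_0n/k}$, so Theorem~\ref{theo:rate} applies. Otherwise the claim
follows from $|\htau-\tau|\le2B$.

For a $q$-way design, $\eta^\top y=\beta^\top D(y)$, so $\omega=0$. The vector
$Z^\top y$ has integer entries and $\ell_1$ norm at most $qn$. There are at most
$2^k\binom{qn+k}{k}\le\{2e(1+qn/k)\}^k$ such vectors. The logarithm of this bound,
divided by $n$, depends only on $q$ and $k/n$ and tends to zero with $k/n$. \qed

\section{Proof of Proposition \ref{prop:misspec}}

Let $P$ and $P'$ be the distributions with baselines $\eta$ and $\eta'$, and with the
same $\tau$ and treatments. Writing $p_i'$ for the success probabilities under $P'$,
\[
\E_P\Big[\Big(\frac{dP'}{dP}\Big)^2\Big]
=\prod_{i=1}^n\Big(1+\E\Big[\frac{(p_i'-p_i)^2}{p_i(1-p_i)}\Big]\Big)
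\le\exp\Big(\frac{\|\eta-\eta'\|_2^2}{8r}\Big).
\]
By Cauchy--Schwarz, any event $E$ satisfies
$P'[E]\le P[E]^{1/2}\exp\{\|\eta-\eta'\|_2^2/(16r)\}$. Thus \eqref{eq:tail} holds
under $P'$, with new constants and with $\omega$ replaced by
$\omega+\|\eta-\eta'\|_2^2/(8r)$. We integrate the tail as before. \qed

\section{Proof of Theorem \ref{theo:ci}}

If $Y$ is drawn from $\PP^*_\tau$, then $\pi(\tau)$ is uniform given $(W,D)$. Failure
to cover implies that $\pi(\tau)\le\alpha/2$ or $\pi(\tau)\ge1-\alpha/2$. By
\eqref{eq:working}, this has probability at most $\alpha e^\omega$.

We prove the first bound in \eqref{eq:efficient}; the second follows by reversing
signs. Let $t=\tau-h/\sqrt{I_n}$. Since $\tau_-<t$ implies $\pi(t)>\alpha/2$, it is
enough to bound the power of the test $\{\pi(t)\le\alpha/2\}$ from below. We compare
it with an infeasible test based on
\[
G=I_n^{-1/2}\sum_iC_i .
\]
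By the central limit theorem for bounded summands, $G$ is asymptotically standard
normal. Let $D'=(D,\lfloor\mu^\top Y\rfloor)$, which takes $N'\le(n+1)N$ values, so
that $\log N'=o(n)$.

\paragraph{The conditional distribution of $G$.}
Fix $g\in\RR$ and let $R_g=\prod_i(1+gC_i/\sqrt{I_n})$. We have $|C_i|\le1$,
$I_n\asymp n$ and $\sum_iC_i^2/I_n\to_p1$, so a Taylor expansion gives
$\log R_g=gG-g^2/2+o_p(1)$. Both $R_g$ and $e^{gG}$ have bounded second moments, the
latter by Hoeffding's lemma. It follows that $\E|R_g-e^{gG-g^2/2}|\to0$.

By Proposition~\ref{prop:decomp}, we may apply Proposition~\ref{prop:summary} with
$H_i=gC_i/\sqrt{I_n}$ and $\rho=|g|/(r\sqrt{I_n})$ for large $n$. As $\E[R_g]=1$, this
shows that
\[
\E\big[(\E[R_g\mid W,D']-1)^2\big]\le\exp(2\rho^2\log N')-1\to0 .
\]
We conclude that
\begin{equation}\label{eq:mgf}
\E[e^{gG}\mid W,D']\to_p e^{g^2/2}\qquad\text{for every }g\in\RR .
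\end{equation}
Let $\nu_n$ be the conditional distribution of $G$ given $(W,D')$, reweighted by
$e^{-hG}$ and normalized. By \eqref{eq:mgf}, its moment generating function converges
in probability, at each point, to that of $\mathcal N(-h,1)$.

Pointwise convergence of moment generating functions on $\RR$ implies weak
convergence \citep{curtiss42}. By convexity, convergence at the rationals is enough.
Any prescribed closeness to the normal distribution function is therefore implied by
sufficient closeness of the moment generating functions at finitely many points.
Hence, for every $z'$,
\begin{equation}\label{eq:size}
\nu_n\big((z'-h,\infty)\big)\to_p1-\Phi(z').
\end{equation}

\paragraph{Comparison of tests.}
By \eqref{eq:decomp}, $S=\sqrt{I_n}\,G+\mu^\top Y$ plus a function of $W$, and $D'$
determines $\mu^\top Y$ to within one. So, given $(W,D')$, the density of $\PP^*_t$
with respect to the true conditional distribution is proportional to
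\[
\exp\big\{-hG+O(\omega+n^{-1/2})\big\},
\]
where the error term is uniform. Fix $z'>z$, and let $\sigma_n$ be the probability of
$\{G>z'-h\}$ under $\PP_t^*$ given $(W,D')$. By \eqref{eq:size},
$\sigma_n\to_p1-\Phi(z')<\alpha/2$.

The test $\varphi=\mathbf 1\{G>z'-h,\ \sigma_n\le\alpha/2\}$ has level $\alpha/2$ under
$\PP_t^*$ given $(W,D')$, and hence also given $(W,D)$. Its true power satisfies
$\E[\varphi]\to1-\Phi(z'-h)$. On the other hand, given $(W,D)$, the test
$\{\pi(t)\le\alpha/2\}$ is the Neyman--Pearson test of $\PP^*_t$ against $\PP^*_\tau$
at level $\alpha/2$. It is thus at least as powerful as $\varphi$ under $\PP^*_\tau$.
Using \eqref{eq:working} twice,
\[
\PP[\pi(t)\le\alpha/2]\ge e^{-2\omega}\,\E[\varphi]\to1-\Phi(z'-h).
\]
Letting $z'$ decrease to $z$ finishes the proof. \qed

\section{Proof of Theorem \ref{theo:lower}}

For any design, take $\eta=0$, let the treatments be fair coins, and compare $\tau=0$
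with $\tau=n^{-1/2}$. The Kullback--Leibler divergence is at most $1/16$, so the
two-point method gives the lower bound $c/n$.

For the other term, let $m=\lceil n/k\rceil$ and $M=2^m$. Split the sample into $k$
nonempty groups of size at most $m$. Each column of $Z$ is supported on one group,
where it takes the value $2^{j-1}$ at the $j$-th member. We construct two mixtures for
a group of size $m$; smaller groups use their marginals.

For $l\in\{0,\dots,M-1\}$ and $\sigma\in\{-1,1\}^m$, let $P^\tau_{l\sigma}$ be the
distribution of the group when its slope is $\log x_l$ and its treatments are binary,
with
\[
x_l=1+\frac{l}{10M^2},\qquad \PP[W_j=1]=\frac12+\frac{\sigma_j}{10}.
\]
Then $0\le\eta_j\le1/20$ and $\Var[W_j]=0.24$, so \eqref{eq:overlap} holds for
$|\tau|\le1$. When $\tau=0$, treatments and outcomes are independent, and the outcome
vector $y$ has probability $x_l^{s(y)}/V(x_l)$. Here $s(y)=\sum_j2^{j-1}y_j$ is a
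bijection onto $\{0,\dots,M-1\}$, and $V(x)=\sum_{s<M}x^s$ satisfies $V(x_l)\le2M$.

We next build a dual basis for these distributions. Let $\sum_sa_{ls}x^s$ be the
polynomial of degree $M-1$ that equals one at $x_l$ and zero at the other nodes. The
Lagrange formula gives $|a_{ls}|\le(30M^2)^{M-1}$. Define
\[
f_{l\sigma}(w,y)=V(x_l)\,a_{l,s(y)}\prod_{j=1}^m
\Big\{\frac12+5\sigma_j\Big(w_j-\frac12\Big)\Big\}.
\]
Under $P^0_{l'\sigma'}$, the factor that depends on $y$ has mean
$\mathbf 1\{l=l'\}$, and the $j$-th factor in the product has mean
$\mathbf 1\{\sigma_j=\sigma_j'\}$. So $f_{l\sigma}$ has mean one if
$(l,\sigma)=(l',\sigma')$ and mean zero otherwise. Moreover,
$|f_{l\sigma}|\le\Gamma:=M^2(30M^2)^M$.

The $M^2$ distributions $P^0_{l\sigma}$ are therefore linearly independent. As the
sample space has $M^2$ points, they form a basis, and any distribution $Q$ on it can
be written as $\sum_{l,\sigma}\E_Q[f_{l\sigma}]\,P^0_{l\sigma}$. Apply this to
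\[
Q_\delta=M^{-2}\sum_{l,\sigma}P^\delta_{l\sigma},\qquad \delta=\frac1{\Gamma M^2m}.
\]
Changing $\tau$ from $0$ to $\delta$ moves each success probability by at most
$\delta/4$. The total variation distance between $Q_\delta$ and $Q_0$ is thus at most
$m\delta/4$, and
\[
\E_{Q_\delta}[f_{l\sigma}]\ge M^{-2}-2\Gamma\cdot\frac{m\delta}4>0 .
\]
These coefficients sum to one, since all the measures involved have total mass one.
Hence $Q_\delta$, which is a mixture of distributions with $\tau=\delta$, is also a
mixture of distributions with $\tau=0$.

Drawing the parameters of the groups independently gives two priors on
$\mathcal P(Z)$, with $\tau=0$ and $\tau=\delta$, under which the data have the same
distribution. Every estimator then has mean squared error at least $\delta^2/4$ at
some member of $\mathcal P(Z)$. Finally, $\log(1/\delta)\le Km2^m$ and $m\le2n/k$,
which gives the claim. \qed

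\section{Proof of Proposition \ref{prop:compute}}

The model \eqref{eq:twoway} is a $2$-way design, so by Corollary~\ref{coro:designs}
we only need to carry out step 3 of Algorithm~1. We use the theorem of
\citet{jerrum04}: the permanent of a nonnegative $n\times n$ matrix can be
approximated within a factor $1+\epsilon$, with failure probability $\zeta$, in time
polynomial in the input size, $1/\epsilon$ and $\log(1/\zeta)$.

Encode $y\in\{0,1\}^n$ by assigning edge $i$ to $a(i)$ if $y_i=1$, and to $b(i)$ if
$y_i=0$. Let $d_u$ be the number of edges assigned to vertex $u$ under the observed
$Y$, so that $\sum_ud_u=n$. Then $y\in A$ exactly when every vertex $u$ is assigned
$d_u$ edges.

Form a matrix $T(t)$ with one row for each edge and $d_u$ columns for each vertex $u$.
Row $i$ has entry $e^{tW_i}$ in the columns of $a(i)$, entry $1$ in the columns of
$b(i)$, and zeros elsewhere. Each $y\in A$ corresponds to $\prod_ud_u!$ permutations,
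and so
\[
\operatorname{per}T(t)=\Big(\prod_ud_u!\Big)\sum_{y\in A}e^{tW^\top y}.
\]
Rounding the entries to relative precision $1/(10n)$ changes the logarithm of the
permanent by less than $1/2$. We can therefore evaluate $\ell$ to within $\pm1$ at all
points of a grid of mesh $1/n$ on $[-B,B]$, in polynomial time and with total failure
probability at most $1/n$. Since $|\ell'|\le n$, the grid point with the largest
estimated value satisfies the requirement of step 3. The failure event adds at most
$4B^2/n$ to the mean squared error. \qed

\end{document}
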